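# The Calderón problem for the planar $p$-Laplacian: bounded measurable coefficients and local data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1<p<\infty$, $p\ne2$. We prove that measurements on an arbitrarily small boundary arc of a planar Lipschitz domain determine every bounded, measurable, uniformly positive weight in the weighted $p$-Laplace equation. They also determine the domain. Measurable anisotropic coefficients are determined up to a bi-Lipschitz change of variables. The proof does not linearize the equation. It uses solutions with very large gradients to create perfect conductors at prescribed interior locations.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a bounded domain, and let $\gamma\in L^\infty(\Omega)$ have a positive lower bound. The Dirichlet-to-Neumann map of
$$\operatorname{div}(\gamma|\nabla u|^{p-2}\nabla u)=0,\qquad u|_{\partial\Omega}=f,$$
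is $\Lambda_\gamma f=\gamma|\nabla u|^{p-2}\partial_\nu u$, understood weakly. Salo and Zhong [SZ] introduced the problem of determining $\gamma$ from $\Lambda_\gamma$.

**Previous results.** For $p\neq2$, the boundary values of a sufficiently regular weight and of its gradient were recovered in [SZ, Br]. Convex hulls of inclusions were recovered in [BKS], and pointwise ordered weights were treated in [GKS]. Cârstea and Feizmohammadi [CF] proved uniqueness for smooth weights in the plane. For $n\ge3$, Lin and Lin [LL] proved local rigidity at smooth weights that are constant in one direction, and the recent preprint [P1] proves uniqueness for smooth weights.

These last three results concern smooth weights and data on the whole boundary. The method of [CF, LL] is to linearize at a solution without critical points. For a measurable weight, the gradient of a solution need not be bounded above or below, so this method is unavailable.

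For $p=2$, bounded measurable coefficients in the plane were treated by Astala and Päivärinta [AP], and in the anisotropic case by Astala, Lassas and Päivärinta [ALP]. Smooth conductivities are determined by the Dirichlet-to-Neumann map on an arbitrary arc [IUY]. In dimension three, nonuniqueness for bounded measurable conductivities has been announced; see the introduction of [P2].

**New results.** Throughout, $p\in(1,\infty)\setminus\{2\}$. Domains are connected but need not be simply connected.

**Theorem 1.** *Let $\Omega\subset\mathbb R^2$ be a bounded Lipschitz domain and $\Gamma\subset\partial\Omega$ a nonempty open arc. Let $\gamma_1,\gamma_2\in L^\infty(\Omega)$ have positive lower bounds. If $\Lambda_{\gamma_1}f=\Lambda_{\gamma_2}f$ on $\Gamma$ for every Lipschitz $f$ compactly supported in $\Gamma$, then $\gamma_1=\gamma_2$ almost everywhere.*

To my knowledge, this is new even for nonsmooth weights with full data, and even for smooth weights with local data. It follows from a more general theorem.

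A *medium* is a bounded Lipschitz domain $\Omega\subset\mathbb R^2$ with a measurable symmetric matrix field $A$ satisfying $C^{-1}I\le A\le CI$. Put
$$W(x,\xi)=(A\xi\cdot\xi)^{p/2},\qquad J(x,\xi)=(A\xi\cdot\xi)^{(p-2)/2}A\xi,$$
$$E(f)=\min\Big\{\int_\Omega W(x,\nabla u)\,dx:\ u\in W^{1,p}(\Omega),\ u|_{\partial\Omega}=f\Big\}.$$
The minimizers are the weak solutions of $\operatorname{div}J(x,\nabla u)=0$; we call them *solutions*. For $A=\gamma^{2/p}I$ we have $E(f)=\langle\Lambda_\gamma f,f\rangle$.

**Theorem 2.** *Let $(\Omega_1,A_1)$ and $(\Omega_2,A_2)$ be media whose domains coincide in a neighborhood of a nonempty open arc $\Gamma\subset\partial\Omega_1$. The following are equivalent.*

*(a) $E_1(f)=E_2(f)$ for every Lipschitz $f$ compactly supported in $\Gamma$.*

*(b) There is a bi-Lipschitz homeomorphism $\Psi:\overline\Omega_1\to\overline\Omega_2$, equal to the identity on $\Gamma$, such that*
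$$A_2\circ\Psi=\frac{D\Psi\,A_1\,D\Psi^T}{|\det D\Psi|^{2/p}}\quad\text{a.e.}\tag{1.1}$$

*If (a) holds and both $A_j$ are scalar, then $\Omega_1=\Omega_2$ and $A_1=A_2$ a.e.*

**Idea of the proof.** Suppose $p>2$. Perturbing a gradient $a$ by $b$ costs, beyond the linear term, about $(|a|+|b|)^{p-2}|b|^2$. A region where a background solution has a huge gradient therefore acts on perturbations as a perfect conductor. Where the background gradient is tiny, perturbations see the original medium. For $p<2$ the same holds for the conjugate equation.

We construct backgrounds of size about $e^{N\phi}$, where $\phi$ is harmonic for the conformal structure of $A$. They come from the Borsuk–Ulam theorem, and their size is identified by counting zeros. Choosing $\phi$ suitably creates a thin capacitor at a given interior point, and its capacity gives the coefficient there. The zero counting is two-dimensional, and we make no claim for $n\ge3$.

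We use the periodic $p$-harmonic functions of Wolff [Wo], which were brought to inverse problems in [SZ]. Seeking only logarithmic asymptotics for rough coefficients follows [AP]. Reaching an interior point by Runge approximation is the idea of Ikehata's probe method [Ik].

**Notation.** Put $p'=p/(p-1)$, $q=\max(p,p')>2$ and $q'=\min(p,p')$. Let $R$ be rotation by $\pi/2$. We identify vector fields with 1-forms and write $\xi\wedge\eta=\xi_1\eta_2-\xi_2\eta_1$. Thus $\xi\wedge R\eta=\xi\cdot\eta$, and $L^TRL=(\det L)R$ for every matrix $L$. We often omit the argument $x$.

**Quoted results.** Besides standard Sobolev and elliptic theory, we use the following.

* **(F1)** A planar $p$-harmonic function is locally $C^{1,\alpha}$, with interior estimates. Unless it is constant, its critical points are isolated [Ma].
* **(F2)** Let $\sigma$ be a measurable, uniformly elliptic symmetric matrix field on $\mathbb R^2$ with $\det\sigma=1$. There is a quasiconformal homeomorphism $h$ of the plane with $Dh\,\sigma Dh^T=(\det Dh)I$. Composition with $h$ turns the Dirichlet integral into $\int\sigma\nabla w\cdot\nabla w$, and the Cauchy–Riemann equations into $\nabla w_2=R\sigma\nabla w_1$. Quasiconformal maps and their inverses preserve null sets and are differentiable a.e., with positive Jacobian [AIM].
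* **(F3)** Let $D$ be a bounded Lipschitz domain and $\sigma$ a measurable, uniformly elliptic matrix field. There is $r>2$ such that every $W^{1,2}$ solution of $\operatorname{div}(\sigma\nabla w)=\mu\in L^\infty(D)$ with zero Neumann data lies in $W^{1,r}(D)$. This is Meyers' estimate for the Neumann problem [Gr, GM].

By (F2), a nonconstant solution of $\operatorname{div}(\sigma\nabla w)=0$ on a domain has $\nabla w\ne0$ a.e. In particular, its level sets are null.

Change of variables shows that (b) implies (a). From now on we assume (a).

## 2. An exterior patch

Fix a point of $\Gamma$. In suitable orthonormal coordinates centered there, both domains are given by $x_2<\psi(x_1)$ inside a box $(-2l_1,2l_1)\times(-2l_2,2l_2)$. Here $\psi$ is Lipschitz, $|\psi|<l_2/2$, and the graph of $\psi$ lies in $\Gamma$. Set
$$\Gamma_0=\{|x_1|<l_1,\ x_2=\psi(x_1)\},\qquad U=\{|x_1|<l_1,\ \psi(x_1)<x_2<l_2\}.$$
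Then $D_j=\Omega_j\cup\Gamma_0\cup U$ is a Lipschitz domain. Extend $A_j$ by $I$ outside $\Omega_j$, and put $\sigma_j=A_j/\sqrt{\det A_j}$.

Let $\mathcal T$ be the space of traces of $W^{1,p}(\Omega_j)$ that vanish outside $\overline{\Gamma_0}$. A cutoff in the box shows that $\mathcal T$ does not depend on $j$. By density, $E_1=E_2=:E$ on $\mathcal T$. Differentiating $E$ gives
$$\int_{\Omega_1}J_1(\nabla u_1)\cdot\nabla w_1=\int_{\Omega_2}J_2(\nabla u_2)\cdot\nabla w_2\tag{2.1}$$
whenever the solutions $u_j$ have a common trace in $\mathcal T$ and the functions $w_j\in W^{1,p}(\Omega_j)$ have a common trace in $\mathcal T$.

Let $u_j$ be the solutions in $D_j$ with the same boundary value, supported in the top side of $U$. Then
$$u_1=u_2\quad\text{in }U.\tag{2.2}$$
Indeed, keep $u_1$ in $U$ and fill $\Omega_2$ with the solution having the same trace in $\mathcal T$. This gives a competitor on $D_2$ with the same energy. By symmetry the two minimal energies are equal, so this competitor is $u_2$.

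Let $x_*=(0,l_2+\delta)$ and $U_0=U\cap B(x_*,2\delta)$, where $0<\delta<\min(l_1,l_2)/4$. This is a circular cap whose chord $\mathcal I$ lies in the top side of $U$.

For $\mu\in L^2(D_j)$ with mean zero, a *potential with source $\mu$* is a function $\phi\in W^{1,2}(D_j)$ satisfying
$$\int_{D_j}\sigma_j\nabla\phi\cdot\nabla\chi=-\int_{D_j}\mu\chi\qquad\text{for all }\chi\in W^{1,2}(D_j).$$
It exists and is unique up to a constant. A source is *admissible* if it lies in $C_c^\infty(U_0)$. Potentials with admissible sources are continuous.

**Proposition 3.** *Let $\phi_j$ be potentials on $D_j$ with the same admissible source $\mu$.*

*(i) The difference $\phi_1-\phi_2$ is constant on $U$.*

*(ii) Suppose this constant is zero and neither $\phi_j$ is constant on $\Omega_j$. Then there are sequences of solutions $u_{j,N}$ in $D_j$, having for each $N$ a common trace in $\mathcal T$ on $\partial\Omega_j$, such that*
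$$\nabla u_{j,N}\to0\quad\text{in }L^p_{\rm loc}(\{\phi_j<0\}\setminus\overline{U_0}),$$
$$|\nabla u_{j,N}|\to\infty\quad\text{in measure on }\Omega_j\cap\{\phi_j>0\}.$$

## 3. Proof of Proposition 3

### 3.1. Wolff coordinates

For $y\in\mathbb R^2\setminus\{0\}$, let $k(y)$ be the unique solution of
$$(y_1^2+k^2)^{(p-2)/2}k=-(p-1)y_2,$$
and put $g(y)=(y_1,k(y))\neq0$. These functions are smooth. Consider the flow
$$\dot y_1=k,\qquad \dot y_2=|g|^{p-2}y_1.$$
It commutes with the dilations $y\mapsto(e^\rho y_1,e^{(p-1)\rho}y_2)$. It is transverse to their orbits, since $y_1\dot y_2-(p-1)y_2\dot y_1=|g|^p$. Reflection in either coordinate axis reverses time.

The orbit $w(\vartheta)$ through $(1,0)$ therefore turns steadily around the circle of dilation orbits. It meets the $y_2$-axis, and then meets the negative $y_1$-axis at some time $T/2$. By reversibility it is $T$-periodic and symmetric in both axes. Hence
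$$y=\big(e^\rho w_1(\vartheta),\,e^{(p-1)\rho}w_2(\vartheta)\big)$$
defines smooth coordinates $(\rho,\vartheta)\in\mathbb R\times(\mathbb R/T\mathbb Z)$ on $\mathbb R^2\setminus\{0\}$. They satisfy
$$\frac{\partial y}{\partial(\rho,\vartheta)}\ \text{ has rows }\ g,\ |g|^{p-2}Rg,\qquad |g|\simeq e^\rho\simeq|y_1|+|y_2|^{1/(p-1)}.\tag{3.1}$$

The functions $\rho$ and $|g|$ are even in each $y_i$. The angle $\vartheta$ is constant on each coordinate half-axis, and $\partial_{y_2}\vartheta=y_1|g|^{-p}$. By homogeneity, the derivatives of $\rho$ and $\vartheta$ are bounded on every set $\{\rho\ge-t\}$. We put $\rho(0)=-\infty$.

### 3.2. Solutions with prescribed zeros

Define
$$\phi_0=\big(\log^+(2\delta/|x-x_*|)\big)^3\ \text{ on }U,\qquad \phi_0=0\ \text{ on }D_j\setminus U.$$
This $C^2$ function vanishes outside $U_0$. It has $\Delta\phi_0>0$ on $U_0$ and positive outward normal derivative on the open chord $\mathcal I$. Choose $\varepsilon_0>0$ with $\Delta\phi_0+\varepsilon_0\mu\ge0$.

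By Green's formula, there are $c_0>0$ and probability measures $m$ on $\mathcal I$ and $\nu$ on $U_0$, all independent of $j$, such that $\phi_j^*=c_0(\phi_0+\varepsilon_0\phi_j)$ satisfies
$$\int_{D_j}\sigma_j\nabla\phi_j^*\cdot\nabla\chi=T\int\chi\,d(m-\nu),\qquad\chi\in C^\infty(\overline{D_j}).\tag{3.2}$$
The measures are proportional to $\partial_2\phi_0\,dx_1$ and $(\Delta\phi_0+\varepsilon_0\mu)\,dx$.

Let $n_0$ be the total number of holes of $D_1$ and $D_2$. For $N>n_0$, choose distinct points $z_1,\dots,z_{N-n_0}\in U_0$ such that $N^{-1}\sum_i\delta_{z_i}\to\nu$ weakly. Divide $\mathcal I$ into $2N$ intervals $\mathcal I_l$ of equal $m$-measure. On each take a tent function vanishing at its endpoints, extended by zero.

For $f$ in the span of these $2N$ functions, let $u_j$ be the solution in $D_j$ with boundary value $f$. The fields $RJ_j(\nabla u_j)$ are curl-free. By (2.2) and (F1), they have a common $C^1$ primitive $v$ on the simply connected set $U$. Impose the conditions
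$$u_1(z_i)=0,\qquad v(z_i)=v(z_1),$$
and require the periods of $RJ_j(\nabla u_j)$ around all holes to vanish.

These are at most $2N-1$ scalar equations, each odd and continuous in $f$. The Borsuk–Ulam theorem gives a solution $f=f_N\ne0$. We obtain solutions $u_{j,N}$ and functions $v_{j,N}\in W^{1,p'}(D_j)$ with
$$\nabla v_{j,N}=RJ_j(\nabla u_{j,N}),\qquad u_{j,N}(z_i)=v_{j,N}(z_i)=0.$$
The two pairs agree in $U$.

We now drop the index $j$. Subsequences will always be chosen for both media at once. For $\lambda>0$ define
$$F_{N,\lambda}=\big(u_N,(\lambda N)^{2-p}v_N\big),\qquad \rho_{N,\lambda}=\frac{\rho(F_{N,\lambda})}N,\qquad\beta_{N,\lambda}=\frac{F_{N,\lambda}^*d\vartheta}N.$$
We omit $\lambda$ when it is $1$.

The function $u_N$ is nonconstant in $U$. By (F1), $F_N$ is a local diffeomorphism in $U$ off a discrete set, so it has only countably many zeros there. Multiplying $f_N$ by $e^{cN}$ adds $c$ to $\rho_N$. We normalize $f_N$ so that $0$ is a median of $\rho_N$ on $U$.

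By (3.1), on $\{F_N\neq0\}$,
$$|\rho_{N,\lambda}-\rho_N|\le C(1+|\log\lambda|)/N.\tag{3.3}$$
On this set, let $P_{N,\lambda}$ be the matrix with rows $\nabla\rho_{N,\lambda}$ and $\beta_{N,\lambda}$, computed by the chain rule. Evaluate $g$ at $F_{N,\lambda}(x)$, put $e=g/|g|$, and let $O$ be the rotation with rows $e,Re$. Then (3.1) shows that
$$OP_{N,\lambda}\ \text{ has rows }\ X,\ \lambda^{2-p}RJ(x,X),\qquad\text{where }X=\frac{\nabla u_N}{N|g|}.\tag{3.4}$$
With $Z=|X|/\lambda$, this gives $|P_{N,\lambda}|\le C\lambda(Z+Z^{p-1})$ and $\det P_{N,\lambda}\simeq\lambda^2Z^p$. Consequently
$$|P_{N,\lambda}|\le C_1(\lambda+\lambda^{-1}\det P_{N,\lambda}),\qquad |P_{N,\lambda}|^{q'}\le C_\lambda(1+\det P_{N,\lambda}).\tag{3.5}$$
Constants are independent of $N$, and depend on $\lambda$ only where indicated.

### 3.3. An argument principle

A *step function* will mean a smooth nondecreasing $H:\mathbb R\to[0,1]$ equal to $0$ near $-\infty$ and to $1$ near $+\infty$.

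**Lemma 4.** *For every step function $H$ and every $0\le\chi\in C^\infty(\overline D)$,*
$$\int_D\chi H'(\rho_{N,\lambda})\det P_{N,\lambda}+\int_DH(\rho_{N,\lambda})\,\nabla\chi\wedge\beta_{N,\lambda}\le T\int\chi\,dm+\frac CN\|\nabla\chi\|_\infty,\tag{3.6}$$
*with $C$ independent of $H$. In particular,*
$$\int_{\{t_1<\rho_{N,\lambda}<t_2\}}\det P_{N,\lambda}\le T(t_2-t_1).\tag{3.7}$$

*Proof.* The form $\omega=H(\rho/N)\,d\vartheta$ is smooth on $\mathbb R^2$. Write $d\omega=G\,dy_1\wedge dy_2$. Then $G\ge0$ is smooth, compactly supported and even in each variable, and $\int G=T$. Put
$$Q(y)=\int_0^{y_2}G(y_1,t)\,dt,\qquad \overline G(y_1)=\int_0^\infty G(y_1,t)\,dt.$$
Thus $|Q(y)|\le\overline G(y_1)$ and $\int_0^\infty\overline G=T/4$.

For a Lipschitz map $F=(u,v)$ with $u=f_N$ on $\partial D$, Stokes' theorem for $-\chi Q(F)\,du$ gives
$$\int_D\chi G(F)\det DF-\int_DQ(F)\,\nabla\chi\wedge\nabla u\le\int_{\mathcal I}\chi\,\overline G(f_N)\,|df_N|.\tag{3.8}$$
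Approximating in $W^{1,p}\times W^{1,p'}$, with the trace of $u$ fixed, extends this to $F=F_{N,\lambda}$. On each $\mathcal I_l$, the function $|f_N|$ rises once from zero and falls back. The right side is therefore at most
$$\frac T2\sum_l\sup_{\mathcal I_l}\chi\le NT\int\chi\,dm+C\|\nabla\chi\|_\infty.$$

The form $\omega+Q\,dy_1$ is closed and vanishes along the $y_1$-axis. It equals $d\Theta$, where
$$\Theta(y)=\int_0^{y_2}\big(H(\rho/N)\,\partial_{y_2}\vartheta\big)(y_1,t)\,dt.$$
The path of integration stays in a closed quadrant, and $\vartheta$ is monotone along it. Hence $|\Theta|\le T$. The function $\Theta$ is Lipschitz, and Stokes' theorem gives
$$\Big|\int_D\nabla\chi\wedge\nabla(\Theta(F))\Big|\le T|\partial D|\,\|\nabla\chi\|_\infty.$$
Substitute $-Q(F)\,du=F^*\omega-d(\Theta(F))$ in (3.8) and divide by $N$. This proves (3.6).

For (3.7), take $\chi=1$, let $H'$ approach $(t_2-t_1)^{-1}1_{(t_1,t_2)}$, and use Fatou's lemma. ∎

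### 3.4. Compactness

Fix $s\in(1,q')$.

**Lemma 5.** *We have $F_N\ne0$ a.e. Along a subsequence there are limits $\rho_\infty,\beta_\infty$ such that, for every $\lambda>0$,*
$$\rho_{N,\lambda}\to\rho_\infty\ \text{ a.e. and weakly in }W^{1,s}(D),\qquad\beta_{N,\lambda}\rightharpoonup\beta_\infty\ \text{ in }L^s(D).$$
*Moreover, $\rho_\infty\in W^{1,r}(D)$ for every $r<2$.*

*Proof.* Let $M(t)=|\{|\rho_N|>t\}|$, where the zeros of $F_N$ are included in the set. Suppose the right side of (3.3) is at most $t/4$. The two functions
$$\min\{(\pm\rho_{N,\lambda}-5t/4)_+,\,t/2\}$$
are Lipschitz functions of $F_N$. Each vanishes on at least half of $U$, equals $t/2$ where $\pm\rho_N>2t$, and has zero gradient where $|\rho_N|\le t$. The Sobolev–Poincaré inequality from $W^{1,1}$ to $L^2$, together with (3.5) and (3.7), gives
$$tM(2t)^{1/2}\le C\big(\lambda M(t)+t/\lambda\big).\tag{3.9}$$

Fix $d\ge1$. Take $t=2^it_0$ and $\lambda^2=2^{di}t_0$. If $t_0=t_0(d)$ is large, these choices are allowed for all $i\ge0$. If $M(2^it_0)\le|D|2^{-di}$, then (3.9) yields
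$$M(2^{i+1}t_0)\le C2^{-di}/t_0\le|D|2^{-d(i+1)},$$
again for large $t_0$. By induction,
$$M(t)\le C_d\,t^{-d}\quad\text{for every }d.\tag{3.10}$$
In particular, $F_N\neq0$ a.e.

Fix $\lambda$. By (3.3), (3.5), (3.7) and (3.10), for $t,\tau\ge1$,
$$|\{|P_{N,\lambda}|>\tau\}|\le C_\lambda\, t\,\tau^{-q'}+C_{d,\lambda}\,t^{-d}.$$
Take $t$ to be a small power of $\tau$, and then take $d$ large. It follows that $P_{N,\lambda}$ is bounded in $L^s$. Passing to the limit in its truncations shows that $\rho_{N,\lambda}$ belongs to $W^{1,s}$ and is bounded there.

Extract a convergent subsequence for $\lambda=1$. By (3.3), the limit $\rho_\infty$ is the same for every $\lambda$. For the angular part, note that
$$\Theta_\lambda(y)=\vartheta(y_1,\lambda^{2-p}y_2)-\vartheta(y)$$
is a bounded, smooth, real-valued function on $\mathbb R^2\setminus\{0\}$, because the two points lie in the same quadrant. Differentiating $H(\rho_N+t)\Theta_\lambda(F_N)$ and letting $t\to\infty$ gives
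$$\beta_{N,\lambda}-\beta_N=N^{-1}\nabla(\Theta_\lambda(F_N))$$
in distributions. The right side tends to zero in distributions, so $\beta_\infty$ is also independent of $\lambda$.

Finally, (3.5) and (3.7) give
$$\int_{\{|\rho_{N,\lambda}|<t\}}(|\nabla\rho_{N,\lambda}|-C_1\lambda)_+\le Ct/\lambda.$$
The left side is a convex functional of the truncation of $\rho_{N,\lambda}$ at $\pm t$. By weak lower semicontinuity, the same bound holds for $\rho_\infty$. Thus
$$|\{|\nabla\rho_\infty|>2C_1\lambda\}|\le Ct\lambda^{-2}+C_d\,t^{-d}.$$
Taking $t$ to be a small power of $\lambda$ proves the last assertion. ∎

### 3.5. The limit satisfies a linear equation

Let $\Sigma_N=\{|\nabla u_N|\le e^{N\rho_N}\}$. After a further extraction, $1_{\Sigma_N}$ converges weak-star in $L^\infty(D)$ to some $\theta\ge0$.

**Lemma 6.** *Almost everywhere, $\beta_\infty=R\sigma\nabla\rho_\infty$. Also, $\theta=0$ a.e. on $\{\nabla\rho_\infty\ne0\}$.*

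*Proof.* We combine monotonicity, in the manner of Minty's trick, with a div–curl argument.

*A pointwise inequality.* Fix a matrix $L$ with $\det L>0$ and a number $\ell>0$. Let $J_0$ be the flux associated with the constant matrix $A_0=\ell^2(L^TL)^{-1}$. Define $\lambda$ by $\lambda^{p-2}=\ell^p/\det L$.

For a unit vector $e$, we have $J_0(L^Te)=\ell^pL^{-1}e$, and hence
$$L^TRe=\lambda^{2-p}RJ_0(L^Te).$$
Thus $OL$ has rows $L^Te$ and $\lambda^{2-p}RJ_0(L^Te)$. Comparing with (3.4), we obtain
$$\det(P_{N,\lambda}-L)=\lambda^{2-p}(X-L^Te)\cdot\big(J(x,X)-J_0(L^Te)\big).$$

Let $\eta(A(x),L,\ell)\le0$ be the infimum of the right side over all $X\in\mathbb R^2$ and all unit vectors $e$. By coercivity, $\eta$ is finite and continuous in its three arguments. By monotonicity of $J_0$, it vanishes when $A(x)=A_0$.

On $\Sigma_N$ we have $|X|\le C_\lambda/N$, so $P_{N,\lambda}\to0$ uniformly there. Therefore
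$$\det(P_{N,\lambda}-L)\ge\eta(A(x),L,\ell)+1_{\Sigma_N}\det L-o(1),\tag{3.11}$$
uniformly on $D$.

*Passage to the limit.* Let $L_1,L_2$ be the rows of $L$. Put $\alpha_N=\rho_{N,\lambda}-L_1\cdot x$ and $\zeta_N=\beta_{N,\lambda}-L_2$, and denote their limits by $\alpha,\zeta$. For a step function $H$ and $0\le\chi\in C_c^\infty(D)$,
$$-\int H(\alpha_N)\,\nabla\chi\wedge\zeta_N=\int\chi H'(\alpha_N)\det(P_{N,\lambda}-L).$$
To justify this, observe that $H(\alpha_N)\zeta_N$ is the pullback under $x\mapsto(x,F_{N,\lambda}(x))$ of a smooth form. That form vanishes near $y=0$ and is bounded together with its derivatives. The identity holds for smooth maps. It survives approximation in $W^{1,p}\times W^{1,p'}$, since its only quadratic term is a bounded multiple of $du\wedge dv$.

Put $\eta_*=\eta(A(\cdot),L,\ell)+\theta\det L$. Lemma 5 and (3.11) give
$$-\int H(\alpha)\,\nabla\chi\wedge\zeta\ge\int\chi H'(\alpha)\,\eta_*.$$
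Let $x_0$ be a Lebesgue point of $\zeta$ and $\eta_*$ at which $\alpha$ is differentiable in the $L^1$ sense. Almost every point qualifies. Apply the inequality with $H((\cdot-\alpha(x_0))/r)$ and $\chi((\cdot-x_0)/r)$, where $H'(0)>0$ and $\chi(0)>0$. Divide by $r$ and let $r\to0$. After integration by parts, we get
$$\big(\nabla\alpha(x_0)\wedge\zeta(x_0)-\eta_*(x_0)\big)\int\chi(y)H'(\nabla\alpha(x_0)\cdot y)\,dy\ge0.$$
The integral is positive. Hence the matrix $P$ with rows $\nabla\rho_\infty,\beta_\infty$ satisfies
$$\det(P(x)-L)\ge\eta(A(x),L,\ell)+\theta(x)\det L\quad\text{a.e.}\tag{3.12}$$
By continuity and a countable dense choice of parameters, (3.12) holds for all $(L,\ell)$ outside a single null set of points $x$.

*Conclusion.* At a point outside this null set, take $L=KA(x)^{-1/2}$, where $K$ is $\ell$ times a rotation. Then $A_0=A(x)$, so
$$\det(PA^{1/2}-K)\ge\theta\det K.$$
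By continuity this also holds for $K=0$.

Choose $K$ to be the orthogonal projection of $PA^{1/2}$ onto the span of $I$ and $R$. The difference is symmetric and trace-free, so its determinant is negative unless it vanishes. Thus $PA^{1/2}=K$ and $\theta\det K=0$. The first identity says $A^{1/2}\beta_\infty=RA^{1/2}\nabla\rho_\infty$, which is $\beta_\infty=R\sigma\nabla\rho_\infty$. The second gives the assertion about $\theta$. ∎

### 3.6. Identification of the limit

Fix $N$. Apply (3.6) with $\lambda=1$ and the step function $H(\cdot+t)$, and let $t\to\infty$. The second integral converges to $\int\nabla\chi\wedge\beta_N$. The first equals
$$N^{-1}\int_D\chi G(F_N)\det DF_N,$$
where $G\geq0$ has integral $T$ and support shrinking to $0$.

Since $F_N$ has countably many zeros in $U$, there are arbitrarily small disjoint discs around the $z_i$ on whose boundaries $F_N\ne0$. In each disc, $F_N$ is $C^1$, has a zero, and has positive Jacobian off a discrete set. The integral formula for the degree shows that its degree about $0$ is a positive integer. For large $t$, the integral of $G(F_N)\det DF_N$ over each disc is therefore at least $T$. The integrand is nonnegative elsewhere. Shrinking the discs gives
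$$\frac TN\sum_i\chi(z_i)+\int_D\nabla\chi\wedge\beta_N\le T\int\chi\,dm+\frac CN\|\nabla\chi\|_\infty.$$
Let $N\to\infty$ and use Lemma 6:
$$\int_D\sigma\nabla\rho_\infty\cdot\nabla\chi\le T\int\chi\,d(m-\nu)\qquad(\chi\ge0).$$
Both sides vanish on constants. Applying this to $\|\chi\|_\infty\pm\chi$ proves equality for every smooth $\chi$.

By (3.2), the function $w=\rho_\infty-\phi^*$ satisfies $\int\sigma\nabla w\cdot\nabla\chi=0$ for smooth $\chi$. It lies in $W^{1,r}$ for all $r<2$. By (F3) and density, we may take $\chi$ to be a potential with any bounded source of mean zero. Thus $w$ is constant.

The functions $\rho_N$ for the two media agree on $U$, and so do their limits. This proves (i).

Now assume the hypotheses of (ii). The constant $w$ is then the same for both media. Multiplying $f_N$ by $e^{-wN}$ leaves $\Sigma_N$ unchanged and makes $\rho_\infty=\phi_j^*$. Outside $U_0$, this is a positive multiple of $\phi_j$.

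Since $\nabla\phi_j\ne0$ a.e. in $\Omega_j$, Lemma 6 gives $|\Sigma_N\cap\Omega_j|\to0$. Off $\Sigma_N$ we have $|\nabla u_N|>e^{N\rho_N}$. This proves the asserted divergence in measure.

Finally, suppose $\rho_\infty<-2\kappa<0$ on a disc $B_{3r}\Subset D$. Then $(\rho_N+2\kappa)_+$ tends to zero in $L^s(B_{3r})$ and is bounded in $W^{1,s}$. By Fubini's theorem, the same is true on suitable concentric circles of radii $r_N\in(2r,3r)$. As $s>1$, the convergence on these circles is uniform.

Hence $|u_N|\le Ce^{-\kappa N}$ on the circles, and by the maximum principle also inside them. Caccioppoli's inequality gives $\nabla u_N\to0$ in $L^p(B_r)$. This completes the proof of Proposition 3. ∎

## 4. The conformal structure

Let $h_j$ be the map given by (F2) for $\sigma_j$. It is holomorphic outside $\overline{\Omega_j}$.

**Proposition 7.** *There is a homeomorphism $\Psi:D_1\to D_2$, equal to the identity on $U\cup\Gamma_0$, such that $h_2\circ\Psi\circ h_1^{-1}$ is holomorphic.*

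*Proof.* We use a Hilbert space form of the classical Bergman–Schiffer relation between the Neumann function and the Bergman kernel.

Give $L^2(D_j;\mathbb R^2)$ the inner product $\int\sigma_j\xi\cdot\xi'$. The operator $*=R\sigma_j$ is an isometry with $*^2=-1$. Let $\Pi_j$ be the orthogonal projection onto $\mathcal G_j=\nabla W^{1,2}(D_j)$. Let $\Pi_j'$ be the projection onto $\mathcal H_j=\mathcal G_j\cap*\mathcal G_j$.

If $\xi\perp\mathcal G_j$, the zero extension of $\sigma_j\xi$ is divergence-free in $\mathbb R^2$, so $*\xi\in\mathcal G_j$. Therefore $*\mathcal G_j=\mathcal G_j^\perp\oplus\mathcal H_j$, and for every $\xi$,
$$\|\Pi_j'\xi\|^2=\|\Pi_j\xi\|^2+\|\Pi_j{*\xi}\|^2-\|\xi\|^2.$$

For $\xi\in C_c^\infty(U_0;\mathbb R^2)$, the field $\Pi_j\xi$ is the gradient of a potential with source $\operatorname{div}\xi$. By Proposition 3(i), $\|\Pi_j\xi\|^2=\langle\Pi_j\xi,\xi\rangle$ is independent of $j$. The same is then true of $\|\Pi'_j\xi\|$.

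By the Riesz representation theorem, a field $\omega$ on $U_0$ extends to an element of $\mathcal H_j$ exactly when $|\langle\omega,\xi\rangle|\le C\|\Pi_j'\xi\|$ for all such $\xi$. Thus $\mathcal H_1$ and $\mathcal H_2$ have the same restrictions to $U_0$.

By (F2), $\mathcal H_j$ consists of the gradients of real parts of elements of
$$\mathcal O_j=\{\Phi\circ h_j:\ \Phi\text{ holomorphic on }h_j(D_j),\ \Phi'\in L^2\}.$$
Hence $\mathcal O_1$ and $\mathcal O_2$ have the same restrictions to $U_0$. In particular, $h_2=\Phi\circ h_1$ on $U_0$ for some holomorphic $\Phi$ on $h_1(D_1)$.

If $c\notin h_2(\overline{D_2})$, then $1/(h_2-c)\in\mathcal O_2$. On $U_0$ it equals $\Phi_c\circ h_1$, with $\Phi_c$ holomorphic on $h_1(D_1)$. The identity theorem gives $(\Phi-c)\Phi_c=1$, so $\Phi$ omits $c$. The image of $\Phi$ is open, and therefore lies in the interior of $h_2(\overline{D_2})$, which is $h_2(D_2)$.

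Exchanging the media gives a holomorphic map in the opposite direction. By the identity theorem it is the inverse of $\Phi$. Put $\Psi=h_2^{-1}\circ\Phi\circ h_1$. The equality $h_2=\Phi\circ h_1$ extends from $U_0$ to $U$ by analyticity, and to $\Gamma_0$ by continuity. ∎

The map $\Psi$ is quasiconformal, maps $\Omega_1$ onto $\Omega_2$, and satisfies
$$D\Psi\,\sigma_1D\Psi^T=(\det D\Psi)\,\sigma_2\circ\Psi\quad\text{a.e.}\tag{4.1}$$
If $\phi_1$ is a potential with admissible source, then $\phi_2=\phi_1\circ\Psi^{-1}$ is a potential with the same source, and $\phi_1=\phi_2$ on $U$.

It remains to determine one scalar factor at almost every point.

## 5. Creating interior conductors

Define
$$B_j=\begin{cases}A_j,&p>2,\\ A_j/\det A_j,&p<2,\end{cases}\qquad V_j(x,\xi)=(B_j(x)\xi\cdot\xi)^{q/2},$$
$$\mathcal D_j(a,b)=V_j(a+b)-V_j(a)-\nabla_\xi V_j(a)\cdot b.$$
We use the elementary estimates
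$$\mathcal D_j(a,b)\simeq(|a|+|b|)^{q-2}|b|^2,\qquad|\mathcal D_j(a,b)-V_j(b)|\le C|a|(|a|+|b|)^{q-1}.\tag{5.1}$$
The *field* of a solution $u_j$ will mean $a_j=\nabla u_j$ if $p>2$, and $a_j=RJ_j(\nabla u_j)$ if $p<2$. In both cases $|a_j|^q\simeq|\nabla u_j|^p$.

**Lemma 8.** *Let $a_j$ be the fields of solutions $u_j$ in $\Omega_j$ with a common trace in $\mathcal T$. For every Lipschitz function $z$ compactly supported in $D_1$, there is a curl-free $b\in L^q(D_2;\mathbb R^2)$ with $b=\nabla z$ on $U$ and*
$$\int_{\Omega_2}\mathcal D_2(a_2,b)\le\int_{\Omega_1}\mathcal D_1(a_1,\nabla z).$$

*Proof.* We compare the three terms of $\mathcal D_j$ separately. The integrals $\int_{\Omega_j}V_j(a_j)$ both equal the energy of the common trace.

Suppose $p>2$. Let $\tilde u$ be the solution in $\Omega_2$ with the trace of $u_1+z$. Glue $\tilde u-u_2$ on $\Omega_2$ to $z$ on $U$, and let $b$ be the gradient of the result. Equality of the minimal energies gives
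$$\int_{\Omega_2}V_2(a_2+b)\le\int_{\Omega_1}V_1(a_1+\nabla z).\tag{5.2}$$
The linear terms agree by (2.1).

Suppose $p<2$. Put $W_j^*(\tau)=V_j(R\tau)=(A_j^{-1}\tau\cdot\tau)^{p'/2}$. Then
$$W_j^*(J_j(\xi))=W_j(\xi),\qquad\nabla W_j^*(J_j(\xi))=p'\xi.$$
Let $\tau_j=J_j(\nabla u_j)$ and $\zeta=R^{-1}\nabla z$. Since $\tau_1+\zeta$ is divergence-free,
$$\mathcal L(f)=\int_{\Omega_1}(\tau_1+\zeta)\cdot\nabla w,\qquad w|_{\partial\Omega_1}=f,$$
defines a bounded linear functional on $\mathcal T$.

The convex functional $E/p-\mathcal L$ is coercive on $\mathcal T$ by Poincaré's inequality. Let $\tilde f$ minimize it, and let $\tilde\tau$ be the flux of the solution in $\Omega_2$ with trace $\tilde f$. The Euler–Lagrange equation and (2.1) give
$$\int_{\Omega_2}(\tilde\tau-\tau_2)\cdot\nabla w_2=\int_{\Omega_1}\zeta\cdot\nabla w_1\tag{5.3}$$
whenever $w_1,w_2$ have a common trace in $\mathcal T$.

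Set $b=R(\tilde\tau-\tau_2)$ on $\Omega_2$ and $b=\nabla z$ on $U$. Given $w_2\in C_c^\infty(D_2)$, a cutoff in the box gives $w_1\in C_c^\infty(D_1)$ agreeing with it on $U\cup\Gamma_0$. By (5.3),
$$\int_{D_2}R^{-1}b\cdot\nabla w_2=\int_{D_1}\zeta\cdot\nabla w_1=0.$$
So $b$ is curl-free. Taking $w_j=u_j$ in (5.3) shows that the linear terms agree.

Finally, the Euler–Lagrange equation and Hölder's inequality give
$$\int_{\Omega_2}W_2^*(\tilde\tau)=E(\tilde f)=\mathcal L(\tilde f)\le E(\tilde f)^{1/p}\Big(\int_{\Omega_1}W_1^*(\tau_1+\zeta)\Big)^{1/p'}.$$
This implies (5.2). ∎

**Proposition 9.** *Let $z$ be Lipschitz and compactly supported in $D_1$. Let $\phi_1$ be a potential with admissible source, nonconstant on $\Omega_1$ and negative on $\overline{\Omega_1}\cap\operatorname{supp}\nabla z$. Then there is a curl-free $b\in L^q(D_2;\mathbb R^2)$ such that*
$$b=\nabla z\ \text{ on }U,\qquad b=0\ \text{ a.e. on }\Psi(\Omega_1\cap\{\phi_1>0\}),$$
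$$\int_{\Omega_2}V_2(b)\le\int_{\Omega_1}V_1(\nabla z).$$

*Proof.* Put $\phi_2=\phi_1\circ\Psi^{-1}$. Let $a_{j,N}$ be the fields of the solutions in Proposition 3(ii), and let $b_N$ be given by Lemma 8. Since $a_{1,N}\to0$ in $L^q(\Omega_1\cap\operatorname{supp}\nabla z)$, (5.1) gives
$$\limsup_N\int_{\Omega_2}\mathcal D_2(a_{2,N},b_N)\le\int_{\Omega_1}V_1(\nabla z).$$
Thus $b_N$ is bounded in $L^q$. Let $b$ be a weak subsequential limit. It is curl-free and equals $\nabla z$ on $U$.

The integrals $\int_{\Omega_2}|a_{2,N}|^{q-2}|b_N|^2$ are also bounded. Since $q>2$, it follows that $b_N\to0$ in measure on $\Omega_2\cap\{\phi_2>0\}$. Hence $b=0$ there.

On a compact set $K\subset\Omega_2\cap\{\phi_2<0\}$, we have $a_{2,N}\to0$ in $L^q$. By (5.1) and weak lower semicontinuity, along the subsequence,
$$\int_KV_2(b)\le\liminf_N\int_K\mathcal D_2(a_{2,N},b_N)\le\int_{\Omega_1}V_1(\nabla z).$$
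Exhaust $\Omega_2\cap\{\phi_2<0\}$ by such sets. Since $\Omega_2\cap\{\phi_2=0\}$ is null, the result follows. ∎

The signs of $\phi_1$ can be prescribed by linear Runge approximation.

**Lemma 10.** *Let $K_1,K_2,K_3$ be disjoint closed Jordan discs in $D_1\setminus\overline{U_0}$, and let $K_i'\subset\operatorname{int}K_i$ be compact. There is a potential with admissible source having any prescribed strict sign on each $K_i'$.*

*Proof.* Put $K=\bigcup K_i$, so that $D_1\setminus K$ is connected. Choose a smooth $\chi$ equal near each $K_i$ to the prescribed value $\pm1$.

Suppose $\omega\in L^2(K)$ is orthogonal to all potentials with admissible sources. These include the constants, so there is a potential $w$ with source $\omega$. By symmetry of $\sigma_1$, $\int\mu w=0$ for every admissible $\mu$. Thus $w$ is constant on $U_0$, and by (F2) it is constant on $D_1\setminus K$. Hence
$$\int_K\omega\chi=-\int_{D_1}\sigma_1\nabla w\cdot\nabla\chi=0.$$
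So potentials with admissible sources approximate $\chi$ in $L^2(K)$. Interior estimates make the approximation uniform on each $K_i'$. ∎

## 6. A thin capacitor

Almost every $x_0\in\Omega_1$ has the following properties:

* $x_0$ is a Lebesgue point of $B_1$, and $\Psi(x_0)$ is a Lebesgue point of $B_2$;
* $\Psi$ is differentiable at $x_0$, and $S=D\Psi(x_0)$ has positive determinant;
* (4.1) holds at $x_0$.

Fix such a point. By (4.1), there is $\kappa>0$ with
$$(\det S)\,V_2(\Psi(x_0),S^{-T}\xi)=\kappa\,V_1(x_0,\xi)\quad\text{for all }\xi.\tag{6.1}$$

**Lemma 11.** $\kappa=1$.

*Proof.* Exchanging the media replaces $\kappa$ by $1/\kappa$, so it suffices to prove $\kappa\le1$.

*Geometry.* Choose orthonormal coordinates $(s,t)$ centered at $x_0$ in which $B_1(x_0)$ is diagonal. Then
$$v_0:=V_1(x_0,e_2)=\min_{\xi_2=1}V_1(x_0,\xi).$$
Thicken a simple arc from $x_0$ into $U$ to obtain a smooth closed Jordan disc $\Delta\subset D_1\setminus\overline{U_0}$. We arrange that $\partial\Delta$ passes through $U$, and that $\Delta$ coincides with $\{t\ge0\}$ near $x_0$.

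Extend $(s,t)$ as arclength and signed distance to a collar $|t|\le3t_0$ of $\partial\Delta$ contained in $D_1\setminus\overline{U_0}$. Cut the collar at a point of $\partial\Delta\cap U$, so that $s\in(s_-,s_+)$. For small $t_0$, there is a compact interval $\mathcal J\subset(s_-,s_+)$ such that all normal segments with $s\notin\operatorname{int}\mathcal J$ lie in $U$. We also take $2t_0<|s_\pm|$.

Fix a small $\varepsilon>0$. For small $r>0$, put
$$d(s)=\min\{\varepsilon r+(|s|-r)_+,\,t_0\}.$$
Let $z=t/d(s)$ in the gap $0\le t\le d(s)$. Set $z=1$ on the rest of $\Delta$ and $z=0$ outside $\Delta$. This function is Lipschitz and compactly supported in $D_1$.

*Upper bound.* On the rectangle $|s|<r$, $0<t<\varepsilon r$, we have $\nabla z=e_2/(\varepsilon r)$. In the rest of the gap $|\nabla z|\le C/d(s)$, so its contribution to the energy is at most
$$C\int_{|s|>r}d(s)^{1-q}\,ds\le C(\varepsilon r)^{2-q}+C.$$
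Since $x_0$ is a Lebesgue point and $q>2$,
$$\limsup_{r\to0}r^{q-2}\int_{\Omega_1}V_1(\nabla z)\le2v_0\varepsilon^{1-q}+C\varepsilon^{2-q},\tag{6.2}$$
with $C$ independent of $\varepsilon$.

*The plates.* Consider the arcs
$$\mathcal C_0=\{s\in\mathcal J,\ t=-\varepsilon^2r\},\qquad\mathcal C_1=\{s\in\mathcal J,\ t=d(s)+\varepsilon^2r\}.$$
These arcs and the part of the gap over $\mathcal J$ lie in the interiors of three disjoint closed Jordan discs in the collar. By Lemma 10, there is a potential $\phi_1$ that is positive on both arcs and negative on that part of the gap. It takes both signs in $\Omega_1$. The rest of the gap lies in $U$, so Proposition 9 applies and gives a field $b$.

The image under $\Psi$ of the open cut collar is simply connected. On it we have $b=\nabla\tilde z$, and $\tilde z$ is continuous because $q>2$. Normalize $\tilde z=z$ on the initial portion $s\le\min\mathcal J$, which lies in $U$.

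The field $b$ vanishes a.e. near each connected arc $\Psi(\mathcal C_i)$. In $\Omega_2$ this follows from $\phi_1>0$, and in $U$ it follows from $b=\nabla z$. Therefore
$$\tilde z=0\ \text{ on }\Psi(\mathcal C_0),\qquad\tilde z=1\ \text{ on }\Psi(\mathcal C_1).$$

*Lower bound.* For small $r$, define $Z_r(y)=\tilde z(\Psi(x_0)+rSy)$ on
$$\mathcal R=(-1+\varepsilon,1-\varepsilon)\times(-2\varepsilon^2,\varepsilon+2\varepsilon^2).$$
By differentiability,
$$r^{-1}S^{-1}\big(\Psi(x_0+ry)-\Psi(x_0)\big)\to y$$
locally uniformly. For small $r$, every vertical segment across $\mathcal R$ therefore meets both rescaled plates. Hence
$$\int_{\mathcal R}|\partial_2Z_r|\ge2(1-\varepsilon).$$

Put
$$c_r(y)=\min_{\xi_2=1}(\det S)\,V_2(\Psi(x_0)+rSy,S^{-T}\xi).$$
These functions have uniform positive upper and lower bounds. By (6.1) and the Lebesgue point property, they converge in measure on $\mathcal R$ to $\kappa v_0$. Change of variables and Hölder's inequality give
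$$r^{q-2}\int_{\Omega_2}V_2(b)\ge\int_{\mathcal R}c_r|\partial_2Z_r|^q\ge\big(2(1-\varepsilon)\big)^q\Big(\int_{\mathcal R}c_r^{-1/(q-1)}\Big)^{1-q}.$$
Let $r\to0$ and use Proposition 9 and (6.2):
$$2\kappa v_0(1-\varepsilon)(\varepsilon+4\varepsilon^2)^{1-q}\le2v_0\varepsilon^{1-q}+C\varepsilon^{2-q}.$$
Multiplying by $\varepsilon^{q-1}$ and letting $\varepsilon\to0$ gives $\kappa\le1$. ∎

**Proof of Theorems 1 and 2.** Lemma 11 gives
$$B_2\circ\Psi=(\det D\Psi)^{-2/q}\,D\Psi\,B_1D\Psi^T\quad\text{a.e. in }\Omega_1.$$
For $p>2$ this is (1.1). For $p<2$, it yields (1.1) because $A_j=B_j/\det B_j$ and $q=p'$.

Taking determinants in (1.1), we find
$$(\det D\Psi)^{2-4/p}=\frac{\det A_2\circ\Psi}{\det A_1}.$$
Since $p\ne2$, the Jacobian has positive upper and lower bounds. By (4.1), both $D\Psi$ and its inverse are bounded. As the domains are Lipschitz, $\Psi$ extends to a bi-Lipschitz homeomorphism $\overline\Omega_1\to\overline\Omega_2$.

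So far, $\Psi$ is known to fix $\Gamma_0$. The construction can be performed at every point of $\Gamma$, with the same maps $h_j$. If two of the resulting arcs overlap, the corresponding holomorphic maps $h_2\circ\Psi\circ h_1^{-1}$ agree on the image of an exterior open set adjoining the overlap. They therefore agree on $h_1(\Omega_1)$. Since $\Gamma$ is connected, all the constructions give the same map on $\Omega_1$, and it fixes $\Gamma$. This proves (b).

If both $A_j$ are scalar, then $\sigma_j=I$, and we may take $h_j$ to be the identity. Then $\Psi$ is holomorphic on $D_1$ and is the identity on $U$, so it is the identity everywhere. Hence $\Omega_1=\Omega_2$, and (1.1) gives $A_1=A_2$ a.e. Taking $A_j=\gamma_j^{2/p}I$ proves Theorem 1. ∎

## References

[AIM] K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton University Press, 2009.

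[ALP] K. Astala, M. Lassas, L. Päivärinta, Calderón's inverse problem for anisotropic conductivity in the plane, *Comm. Partial Differential Equations* 30 (2005).

[AP] K. Astala, L. Päivärinta, Calderón's inverse conductivity problem in the plane, *Ann. of Math.* 163 (2006).

[Br] T. Brander, Calderón problem for the $p$-Laplacian: first order derivative of conductivity on the boundary, *Proc. Amer. Math. Soc.* 144 (2016).

[BKS] T. Brander, M. Kar, M. Salo, Enclosure method for the $p$-Laplace equation, *Inverse Problems* 31 (2015).

[CF] C. I. Cârstea, A. Feizmohammadi, Two uniqueness results in the inverse boundary value problem for the weighted $p$-Laplace equation, arXiv:2405.04123.

[GM] T. Gallouët, A. Monier, On the regularity of solutions to elliptic equations, *Rend. Mat. Appl.* 19 (1999).

[Gr] K. Gröger, A $W^{1,p}$-estimate for solutions to mixed boundary value problems for second order elliptic differential equations, *Math. Ann.* 283 (1989).

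[GKS] C.-Y. Guo, M. Kar, M. Salo, Inverse problems for $p$-Laplace type equations under monotonicity assumptions, *Rend. Istit. Mat. Univ. Trieste* 48 (2016).

[Ik] M. Ikehata, Reconstruction of the shape of the inclusion by boundary measurements, *Comm. Partial Differential Equations* 23 (1998).

[IUY] O. Imanuvilov, G. Uhlmann, M. Yamamoto, The Calderón problem with partial data in two dimensions, *J. Amer. Math. Soc.* 23 (2010).

[LL] C.-L. Lin, Y.-H. Lin, A rigidity result for the weighted $p$-Laplace equation in higher dimensions, arXiv:2610.05866.

[Ma] J. J. Manfredi, $p$-harmonic functions in the plane, *Proc. Amer. Math. Soc.* 103 (1988).

[P1] *On an inverse boundary value problem for the weighted $p$-Laplace equation*, preprint, arXiv:2612.07881.

[P2] *Boundary measurements and unique continuation for scalar Hölder conductivities*, preprint, arXiv:2612.10207.

[SZ] M. Salo, X. Zhong, An inverse problem for the $p$-Laplacian: boundary determination, *SIAM J. Math. Anal.* 44 (2012).

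[Wo] T. H. Wolff, Gap series constructions for the $p$-Laplacian, *J. Anal. Math.* 102 (2007).
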